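\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newenvironment{demo}[1][Proof]{\noindent\emph{\textbf{#1:}}}{\hfill$\square$\\}
\newcommand{\step}[1]{\medskip\noindent{\bf $\bullet$ #1.}\ }
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}
\numberwithin{equation}{section}

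\begin{document}

\title{\bf Decay of semilinear damped wave equations on surfaces:\\ a necessary and sufficient geometric condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On an arbitrary closed surface, we determine the damping regions which stabilize
$$\partial_{tt}^2u+\gamma(x)\partial_tu=\Delta u-\alpha u-f(x,u)$$
for every defocusing nonlinearity $f$. They are those which do not fit inside a proper strictly convex domain, connected or not. If the damping is positive near a compact set contained in no such domain, then every solution tends weakly to zero, for every $\Cc^1$ nonlinearity of polynomial growth. The convergence is strong when the linear semigroup has an integrable semi-uniform decay. Conversely, for each proper strictly convex domain, we construct a smooth increasing nonlinearity and a non-stationary periodic solution which vanishes on the domain. The criterion neither implies nor follows from the geometric control condition.
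\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the long-time behaviour of the solutions of
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
\partial_{tt}^2u+\gamma(x)\partial_tu=\Delta u-\alpha u-f(x,u)~~&(x,t)\in\Omega\times(0,+\infty)\\
(u,\partial_tu)(0)\in H^1(\Omega)\times L^2(\Omega).
\end{array}\right.
\end{equation}
Our standing assumptions are those of Joly and Laurent \cite{JL}, in the case without boundary:
\begin{enumerate}[(i)]
\item $\Omega$ is a smooth compact connected Riemannian surface without boundary.
\item $\alpha$ is a positive constant.
\item $\gamma\in L^\infty(\Omega)$ is non-negative.
\item $f\in\Cc^1(\Omega\times\RR,\RR)$ satisfies $uf(x,u)\geq0$ and, for some $p\geq1$,
$$|f|+|\nabla_xf|\leq C(1+|u|)^p,\qquad|\partial_uf|\leq C(1+|u|)^{p-1}.$$
\end{enumerate}
The remaining hypothesis of \cite{JL} is optional here. It concerns the semigroup $e^{At}$ of the linear equation ($f=0$).
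\begin{enumerate}[(i)]
\setcounter{enumi}{4}
\item $\|e^{At}U\|_{H^1\times L^2}\leq h(t)\|U\|_{H^2\times H^1}$, where $h(t)\to0$ and $h^{1-\sigma}\in L^1(\RR_+)$ for all small $\sigma\geq0$.
\end{enumerate}
It holds in particular under the geometric control condition, which asks that every geodesic enter the damping region \cite{RT,BLR}.

When $f=0$, any non-zero damping brings all solutions to rest \cite{Daf}. When $f\neq0$, the difficulty is to exclude moving solutions whose velocity vanishes in the damping region. The known results do this either by assuming that $f$ is analytic in $u$, or by assuming that the undamped region has a special shape. We ask which damping regions work for \emph{all} nonlinearities. The answer involves the following notion.

\begin{defi}\label{defi}
A \emph{convex enclosure} is a smooth compact subsurface $D$ of $\Omega$, not necessarily connected, such that $\emptyset\neq D\neq\Omega$ and $\partial D$ has positive geodesic curvature. The sign is such that geodesics tangent to $\partial D$ lie locally outside the interior of $D$. A set is \emph{enclosed} if it is contained in a convex enclosure.
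\end{defi}

\begin{theorem}\label{th-main}
Assume {\normalfont(i)} and {\normalfont(ii)}. For a non-empty compact set $K\subset\Omega$, the following are equivalent.
\begin{itemize}
\item[a)] $K$ is not enclosed.
\item[b)] For every damping which is positive near $K$ and every $f$ satisfying {\normalfont(iv)}, every solution of \eqref{eq} tends to $0$ weakly in $H^1\times L^2$ as $t\to+\infty$.
\item[c)] Property b) holds for smooth dampings, smooth solutions, and smooth $f$ satisfying {\normalfont(iv)} with $\partial_uf$ positive and bounded.
\item[d)] For every smooth real time-periodic potential $V$, the only smooth time-periodic solution of $\partial^2_{tt}z-\Delta z+Vz=0$ which vanishes for all times on a fixed neighborhood of $K$ is $z=0$.
\end{itemize}
\end{theorem}

This follows from two results about a fixed damping. The first one needs neither analyticity nor a linear decay rate. It applies for instance to $f=|u|^{p-1}u$ for every real $p>1$.

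\begin{theorem}\label{th-pos}
Assume {\normalfont(i)-(iv)}. Suppose that $\gamma>0$ almost everywhere in a neighborhood of a non-empty compact set which is not enclosed. Then every solution of \eqref{eq} satisfies
$$(u,\partial_tu)(t)\rightharpoonup0\quad\text{in }H^1\times L^2\text{ as }t\to+\infty.$$
If {\normalfont(v)} also holds, the convergence is strong, and it is uniform for initial data in bounded subsets of $H^{1+\sigma}\times H^\sigma$, for any $\sigma\in(0,1]$.
\end{theorem}

\begin{theorem}\label{th-neg}
Assume {\normalfont(i)} and {\normalfont(ii)}, and let $D$ be any convex enclosure. There exist $f\in\Cc^\infty(\Omega\times\RR,\RR)$ satisfying {\normalfont(iv)}, with $f(x,0)=0$ and $0<\partial_uf\leq C$, and a smooth, real, time-periodic and non-stationary function $u$ such that
$$\partial^2_{tt}u=\Delta u-\alpha u-f(x,u)\ \text{ in }\Omega\times\RR,\qquad u=0\ \text{ in }D\times\RR.$$
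In particular, $u$ solves \eqref{eq} for every damping supported in $D$.
\end{theorem}

Sections \ref{sec-app1} to \ref{sec-app3} contain the following examples.
\begin{itemize}
\item On a flat torus, an arbitrarily thin damping along a non-contractible loop stabilizes all nonlinearities in the weak sense, although whole bands of geodesics may be trapped.
\item On every closed surface, there are dampings which satisfy the geometric control condition and fail for some smooth nonlinearity.
\item On a hyperbolic surface, a smooth damping along a connected filling set stabilizes all nonlinearities strongly, whereas a damping in a small disk does not.
\end{itemize}
So the analyticity assumption cannot be removed from \cite[Theorems 1.1 and 12.1]{JL}.

\medskip

Let us place these results in the literature. Stabilization for non-analytic $f$ was obtained by Zuazua \cite{Zua} and by Dehman, Lebeau and Zuazua \cite{DLZ}, in geometries where classical Carleman estimates apply. For analytic $f$, Joly and Laurent showed that the geometric control condition is enough \cite{JL13}, and then that a fast semi-uniform decay is enough \cite{JL}. Laurent and Loyola \cite{LL} proved unique continuation under the geometric control condition in finite time. The closest predecessor of Theorem \ref{th-pos} is \cite[Theorem 1.2]{JL}, which assumes (v) and the existence of a strictly pseudo-convex foliation. We do not construct a foliation: we study the support of a possible invisible solution. Our Carleman estimate is a global-in-time variant of the uniqueness theorem of Lerner and Robbiano for weakly pseudo-convex surfaces \cite{LR}. The link between convex foliations of surfaces and closed geodesics was used in control theory by Betelu, Gulliver and Littman \cite{BGL}.

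On the negative side, Alinhac and Baouendi \cite{AB} gave local counterexamples to unique continuation with time-dependent potentials. Global ones under the geometric control condition are recent. Liao, L\"u and Zhang \cite{LLZ} obtain a real potential in a particular planar domain, by assembling flat counterexamples along the sides of polygons. Filippas, Laurent and L\'eautaud \cite{FLL} obtain complex potentials and periodic solutions vanishing on disjoint Euclidean disks. These equations are linear, and their potential may depend freely on time. This freedom is absent from \eqref{eq}, which is autonomous, and the distinction is real: for analytic $f$, the nonlinear problem has unique continuation in those geometries, see \cite[Remark 1.13]{FLL}. We know of no earlier necessary and sufficient condition for \eqref{eq}.

To prove Theorem \ref{th-neg}, we surround $D$ by a convex geodesic polygon and start from a solution which is very small there. We cancel this leak by a source placed just outside the sides. The source is emitted by high-frequency beams running along the sides, through a term $g(x)u^2$ with a rapidly oscillating coefficient. A much smaller leak remains, and we repeat the operation closer to the polygon. The corners let the beams escape to a region where $f$ can absorb them. Each coefficient $g$ has narrow gaps through which all later beams pass. The generation of low frequencies by a beam is the rectification of nonlinear optics \cite{JMR}, and the use of an oscillating coefficient resembles quasi-phase matching \cite{ABDP}. The iteration is of Nash--Moser type. That analytic nonlinear systems can violate Holmgren's theorem was discovered by M\'etivier \cite{Met}.

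Our results have the following limits.
\begin{itemize}
\item We do not treat surfaces with boundary or higher dimensions.
\item Without (v), we prove weak convergence only.
\item The nonlinearity of Theorem \ref{th-neg} depends on $x$.
\item For a fixed continuous damping, one borderline case is left: every compact subset of $\{\gamma>0\}$ is enclosed, but $\supp\gamma$ is not.
\end{itemize}

Sections \ref{sec-red} and \ref{sec-ucp} prove Theorem \ref{th-pos}. Section \ref{sec-per} deduces Theorem \ref{th-neg} from an iteration step, which is established in Sections \ref{sec-beam} and \ref{sec-step}. The applications follow, and an appendix contains a linear estimate.

\section{Notations and basic facts}\label{sec-not}

Equation \eqref{eq} is globally well posed in $H^1\times L^2$, see \cite[Section 2]{JL}. The energy
$$E=\int_\Omega\Big(\frac12\big(|\nabla u|^2+\alpha u^2+|\partial_tu|^2\big)+\int_0^uf(x,\xi)\,{\rm d}\xi\Big)$$
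controls the norm of the solution, and $\partial_tE=-\int_\Omega\gamma|\partial_tu|^2$. From now on, the time is written as the first variable.

A \emph{small ball} is a geodesic ball whose radius is less than a fixed small fraction of the convexity radius. A subset of a small ball is \emph{convex} if it contains the short geodesic $[x,x']$ between any two of its points. A cut-off function \emph{at scale $d$} has derivatives of order $n$ bounded by $C_nd^{-n}$. Pushing its boundary slightly outwards, we can always enlarge a convex enclosure. So an enclosed compact set lies in the interior of a convex enclosure.

We set $\TT=\RR/2\pi\ZZ$. For $\lambda\geq1$ and functions on $\TT\times\Omega$, let
$$\|u\|_{\sigma,\lambda}=\big\|\big(1+\lambda^{-2}(-\partial^2_{tt}-\Delta)\big)^{\sigma/2}u\big\|_{L^2}\simeq\|u\|_{L^2}+\lambda^{-\sigma}\|u\|_{H^\sigma}.$$
These norms decrease with $\lambda$. For integers $n$ and $\sigma$, the Sobolev and Moser inequalities give, uniformly in $\lambda$,
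\begin{equation}\label{moser}
\begin{gathered}
\|u\|_{\Cc^n}\leq C_n\lambda^{n+2}\|u\|_{n+2,\lambda},\\
\|uv\|_{\sigma,\lambda}\leq C_\sigma\big(\|u\|_{L^\infty}\|v\|_{\sigma,\lambda}+\|v\|_{L^\infty}\|u\|_{\sigma,\lambda}\big).
\end{gathered}
\end{equation}
Multiplication by a cut-off function at scale $1/\lambda$ is uniformly bounded for $\|\cdot\|_{\sigma,\lambda}$.

\section{Reduction to a unique continuation problem}\label{sec-red}

We consider real solutions of
\begin{equation}\label{eq-z}
\partial^2_{tt}z-\Delta z+Vz=0\ \text{ in }\RR\times\Omega,\qquad(z,\partial_tz)\in L^\infty(\RR,H^1\times L^2),
\end{equation}
where $|V|\leq C(1+|w|)^p$ for some $w\in L^\infty(\RR,H^1)$. We denote by $S$ the smallest closed subset of $\Omega$ such that $z$ vanishes outside $\RR\times S$.

\begin{theorem}\label{th-ucp}
If $z\not\equiv0$, then every non-empty compact subset of $\Omega\setminus S$ is enclosed.
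\end{theorem}

We prove this in the next section, and first derive its consequences.\\

\begin{demo}[Proof of Theorem \ref{th-pos}]
Let $u_n$ be solutions with bounded energy, defined on intervals $[-\tau_n,\tau_n]$ with $\tau_n\to\infty$, and such that $\iint\gamma|\partial_tu_n|^2\to0$. We claim that $(u_n,\partial_tu_n)(0)\rightharpoonup0$.

By Ascoli's theorem, a subsequence of $(u_n,\partial_tu_n)$ converges in $H^{\sigma}\times H^{\sigma-1}$ for all $\sigma<1$, locally uniformly in time. The limit $(w,\partial_tw)$ belongs to $L^\infty(\RR,H^1\times L^2)$. It satisfies $\gamma\partial_tw=0$ and solves the undamped equation. For $h\in\RR$, the function $z=w(\cdot+h)-w$ solves \eqref{eq-z}, with
$$|V|\leq C(1+|w|+|w(\cdot+h)|)^{p}.$$
It vanishes near a compact set which is not enclosed, so $z=0$ by Theorem \ref{th-ucp}. Thus $w$ is stationary. Multiplying its equation by $w$ and using (iv), we get $w=0$. This proves the claim.

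Since $\int_0^\infty\!\int\gamma|\partial_tu|^2<\infty$, the claim applies to $u_n=u(t_n+\cdot)$ whenever $t_n\to\infty$. This gives the weak convergence.

Assume now (v). By \cite[Propositions 3.3 and 3.4]{JL}, a sequence $(u_n,\partial_tu_n)(t_n)$ with $t_n\to\infty$ is relatively compact in $H^1\times L^2$ in two cases: when the $u_n$ are all the same solution, and when their initial data are bounded in $H^{1+\sigma}\times H^\sigma$. The first case gives the strong convergence. If the uniformity failed, there would be solutions as in the second case whose energy is at least $\varepsilon>0$ on $[0,T_n]$, with $T_n\to\infty$. By the pigeonhole principle, we can choose $t_n\in[T_n/2,T_n]$ so that the energy dissipated during $[t_n-\sqrt{T_n},t_n+\sqrt{T_n}]$ tends to $0$. The claim and the compactness then show that the energy at time $t_n$ tends to $0$, a contradiction.
\end{demo}

\begin{demo}[Proof of Theorem \ref{th-main}]
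Theorems \ref{th-pos} and \ref{th-ucp} show that a) implies b) and d), and b) contains c). If a) fails, then $K$ lies in the interior of a convex enclosure $D$. Let $u$ be given by Theorem \ref{th-neg}. With a smooth damping supported in $D$ and positive on $K$, it contradicts c). The function $z=\partial_tu$ contradicts d).
\end{demo}

\section{Unique continuation theorems}\label{sec-ucp}

In this section, $z\not\equiv0$ solves \eqref{eq-z}. By the definition of $S$, an open set which meets $S$ meets it in a set of positive measure.

\subsection{Unique continuation through weakly convex curves}

\begin{lemma}\label{lem-max}
Let $O\subset\Omega$ be open and let $\psi\in\Cc^\infty(O)$ have no critical point. Assume that, at every point of $S\cap O$, we have $\nabla^2\psi(T,T)\geq0$ for $T\in\ker{\rm d}\psi$. Then the set where $\psi_{|S\cap O}$ attains its supremum cannot be both non-empty and compact.
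\end{lemma}

\begin{demo}
Suppose that this set $Z$ is non-empty and compact, and normalize $\psi=0$ on $Z$. Choose $\chi\in\Cc^\infty_c(O)$ equal to $1$ near $Z$. Set
$$X=\frac{\nabla\psi}{|\nabla\psi|^2},\qquad Y=X+\frac12\div X,\qquad\varphi=e^{\Lambda\psi}.$$
The operator $Y$ is skew-symmetric and $X\psi=1$. We fix $\Lambda$ so large that $X(|\nabla\varphi|^2)>0$ on $\supp\chi$. Conjugating the wave operator by $e^{\tau\varphi}$ gives
$$P_\tau=\partial^2_{tt}-\Delta-\tau^2|\nabla\varphi|^2+2\tau\nabla\varphi\cdot\nabla+\tau\Delta\varphi.$$

\step{Step 1: a Carleman estimate} Let $v\in H^2(\RR\times\Omega)$ have compact support in $\RR\times(S\cap\supp\chi)$. Integrations by parts give $\langle\partial^2_{tt}v,Yv\rangle=0$ and
\begin{align*}
\langle-\Delta v,Yv\rangle&=\iint\langle\nabla_{\nabla v}X,\nabla v\rangle-\frac14\iint(\Delta\div X)v^2,\\
\langle-|\nabla\varphi|^2v,Yv\rangle&=\frac12\iint X(|\nabla\varphi|^2)v^2.
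\end{align*}
Let $\mathbf n=\nabla\psi/|\nabla\psi|$ and let $T$ be a unit vector orthogonal to $\mathbf n$. For $\xi=\xi_1T+\xi_2\mathbf n$, the mixed terms cancel in the expression of $\nabla X$, and
$$\langle\nabla_\xi X,\xi\rangle=|\nabla\psi|^{-2}\big(\xi_1^2\,\nabla^2\psi(T,T)-\xi_2^2\,\nabla^2\psi(\mathbf n,\mathbf n)\big).$$
Hence $\langle\nabla_{\nabla v}X,\nabla v\rangle\geq-C|Xv|^2$. Moreover, $\nabla\varphi$ is a positive multiple of $X$, so the last two terms of $P_\tau$ contribute at least $c\tau\|Xv\|^2-C\tau\|v\|^2$. For large $\tau$, we obtain $\langle P_\tau v,Yv\rangle\geq c(\tau\|Xv\|^2+\tau^2\|v\|^2)$, and therefore
\begin{equation}\label{carl}
\tau^2\|Xv\|^2+\tau^3\|v\|^2\leq C\|P_\tau v\|^2.
\end{equation}
By mollification in time and elliptic regularity, \eqref{carl} extends to $v\in H^1$ with the same support condition and with $P_\tau v\in L^2$.

Cover $\supp\chi$ by finitely many flow boxes of $X$. By the trace theorem for $w$, the potential $V(t,\cdot)$ is bounded in $L^2$ of each integral curve in these boxes, uniformly in $t$. The one-dimensional Sobolev inequality along these curves gives
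$$\|Vv\|^2\leq C\|v\|(\|v\|+\|Xv\|).$$
So \eqref{carl} remains true with $P_\tau+V$ in place of $P_\tau$.

\step{Step 2: a long cut-off in time} We have $\varphi\leq1$ on $S\cap O$. There is $\delta>0$ such that $\varphi\leq1-2\delta$ on the compact set $S\cap\supp\nabla\chi$. Let $\theta\in\Cc_c^\infty(\RR)$ equal $1$ near $0$. We apply the estimate to $v=e^{\tau\varphi}\theta(t/R)\chi z$, with $R\geq1$. Since $z$ is bounded in the energy space, the two commutators give
$$\tau^3\|v\|^2\leq C\big(Re^{2\tau(1-2\delta)}+R^{-1}e^{2\tau}\big).$$
With $R=e^{2\tau\delta}$, the right-hand side is $2Ce^{2\tau(1-\delta)}$. Letting $\tau\to\infty$, we find that $z=0$ for all times on $\{\chi=1\}\cap\{\varphi>1-\delta\}$. This set is a neighborhood of $Z\subset S$, which is absurd.
\end{demo}

\subsection{Convexity of the zero set}

\begin{lemma}\label{lem-conv}
If $B$ is a small ball, then each connected component of $B\setminus S$ is convex.
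\end{lemma}

\begin{demo}
Two points of a component are joined in it by a broken geodesic. By induction, it suffices to prove that if $[x,x_0]$ and $[x_0,x_1]$ avoid $S$, then so does the triangle $xx_0x_1$. We may assume that this triangle is not degenerate.

Let $\vartheta$ be the polar angle at $x$, measured from $[x,x_0]$. If $S$ meets the triangle, then $\vartheta$ attains its minimum over the intersection on a compact set $Z$. This set avoids the two given sides. Hence, in a small neighborhood $O$ of $Z$, the points outside the triangle have a larger angle than $x_1$. Thus $Z$ is the set of maxima of $-\vartheta$ on $S\cap O$. The level curves of $\vartheta$ are geodesics, so this contradicts Lemma \ref{lem-max}.
\end{demo}

\begin{lemma}\label{lem-geo}
Let $\Gamma\subset S$ be a simple closed two-sided geodesic, and assume that a one-sided open collar of $\Gamma$ avoids $S$. Then, on the other side and arbitrarily close to $\Gamma$, there is a smooth closed graph over $\Gamma$ which is strictly convex as the boundary of the region containing $\Gamma$.
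\end{lemma}

\begin{demo}
Use Fermi coordinates $(\theta,\varrho)$, in which $S\subset\{\varrho\geq0\}$. Let $\kappa(\varrho)$ be the curvature of a graph $\varrho(\theta)$, as the boundary of the region below it. The linearization of $\kappa$ at $0$ is $-\partial^2_{\theta\theta}-\mathsf K$, where $\mathsf K$ is the Gauss curvature. Let $\mu_1$ be its first eigenvalue, and let $\varphi_1>0$ be a corresponding eigenfunction.

If $\mu_1\neq0$, set $\varrho_\epsilon=\epsilon\varphi_1$. Then $\kappa(\varrho_\epsilon)=\epsilon\mu_1\varphi_1+O(\epsilon^2)$. If $\mu_1=0$, the linearization is invertible on $\varphi_1^\perp$. The implicit function theorem then gives a smooth family $\varrho_\epsilon=\epsilon\varphi_1+O(\epsilon^2)$ such that $\kappa(\varrho_\epsilon)$ is a multiple of $\varphi_1$.

In both cases, the graphs foliate a neighborhood of $\Gamma$, and the curvature of each leaf is everywhere positive, everywhere zero or everywhere negative. If it were non-positive for all small $\epsilon\geq0$, the function $\psi=-\epsilon$ would contradict Lemma \ref{lem-max}, with $Z=\Gamma$.
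\end{demo}

\subsection{Proof of Theorem \ref{th-ucp}}

Let $K\subset\Omega\setminus S$ be compact and non-empty. The set $\Omega\setminus S$ is locally convex, but it may have infinitely many components or infinitely long cusps. We first truncate it.

\step{Step 1: truncation} Fix a geodesic triangulation of $\Omega$ by very small triangles. Call \emph{piece} a component of $T\setminus S$, where $T$ is a closed triangle. Pieces are convex by Lemma \ref{lem-conv}. Each point of $\Omega\setminus S$ has a neighborhood covered by the finitely many pieces which contain it. So only finitely many pieces meet $K$ or contain a vertex. Let $U$ be the interior of their union. It contains $K$ and all the vertices which are not in $S$.

A point of $\partial U\setminus S$ lies inside an edge $e$. The whole component of $e\setminus S$ which contains this point separates a selected piece from a non-selected one. This component contains no vertex, so it is an open segment with both ends in $S$. We call it a \emph{cut}. There are finitely many cuts, and $U$ is a union of components of the set obtained by removing them from $\Omega\setminus S$.

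If a cut meets a component of $B\setminus S$, for a small ball $B$, then it crosses this convex set completely. Hence the components of $B\cap U$ are convex too.

Let $\widehat U$ be the completion of $U$ for the length distance, taken component by component. A Cauchy sequence eventually stays in one component of some $B\cap U$. So $\widehat U$ is locally isometric to a closed convex set with non-empty interior. It is compact because there are finitely many pieces. Thus $\widehat U$ is a compact surface with interior $U$, whose boundary consists of finitely many locally convex closed curves. This boundary is not empty, since $S\neq\emptyset$ and $\Omega$ is connected.

At the end of a cut, $\widehat U$ has a corner with angle less than $\pi$. Indeed, the cut points into the interior of a convex component of $B\setminus S$. Consequently, a boundary curve which is a closed geodesic contains no cut, and its image in $\Omega$ lies in $S$.

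\step{Step 2: boundary curves which are not closed geodesics} Inscribe in such a curve a geodesic polygon with very short sides, having at least one angle less than $\pi$. By local convexity, it lies in $\widehat U$ and all its angles are at most $\pi$.

Move a vertex with angle less than $\pi$ slightly inwards along its bisector. Its angle stays less than $\pi$, and the two neighboring angles decrease strictly. Going once around the polygon in this way, with smaller and smaller displacements, we obtain a polygon in $U$ all of whose angles are less than $\pi$. Replace each side by an arc of small positive curvature, and round the corners. This gives a smooth strictly convex curve in $U$, as close as we wish to the original one. We remove from $\widehat U$ the thin collar between the two curves, which does not meet $K$.

\step{Step 3: boundary curves which are closed geodesics} Suppose that two distinct points of such curves have the same image $x\in S$. Then $U$ contains two disjoint half-disks centered at $x$, and these must be opposite. So $S$ is contained in a geodesic near $x$, which is impossible because a geodesic has measure zero.

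Thus, after Step 2, the remaining surface is embedded in $\Omega$, and each of its geodesic boundary curves satisfies the assumptions of Lemma \ref{lem-geo}. We add to it the thin collars bounded by the curves given by that lemma. The result is a convex enclosure which contains $K$. \hfill$\square$

\section{Undamped periodic solutions: proof of Theorem \ref{th-neg}}\label{sec-per}

\subsection{The polygon and its corridors}

Let $D$ be a convex enclosure and let $r$ be the signed distance to $\partial D$, positive outside $D$. Near $\partial D$, the level curves of $r$ are strictly convex. Fix $L>0$ so small that each geodesic tangent to $\partial D$ at $s=0$ satisfies $r\geq cs^2$ for $|s|\leq L$. Then fix $r_0\ll L^2$ and set
$$\Uc=\{|r|<r_0\}.$$

Draw the tangent geodesics at finitely many closely spaced points of $\partial D$. In the collar, they are graphs over $\partial D$. Two nearby ones cross exactly once, transversally, between their points of tangency. Their lower envelope therefore bounds a geodesic polygon $\Pi\supset D$, with $\partial\Pi\subset\{r<r_0/4\}$ and with all angles less than $\pi$. The side of index $\nu$ lies on a tangent segment $\Gamma_\nu$ of length $2L$, which meets $\Pi$ only along this side.

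Consider the geodesics orthogonal to the normal geodesic at the middle of $\Gamma_\nu$. They give coordinates $(s,y_\nu)$ on a thin strip $\Sc_\nu=\{|s|\leq L,\ |y_\nu|\leq\delta_0\}$, in which the metric is
$${\rm d}s^2+J(s,y_\nu)^2{\rm d}y_\nu^2.$$
We have $\Gamma_\nu=\{y_\nu=0\}$ and $y_\nu\leq0$ on $\Pi\cap\Sc_\nu$. The ends $\{|s|\geq L/2\}$ of the strip lie outside $\overline\Uc$. Near the vertex shared by the sides $\nu$ and $\nu'$, the pair $(y_\nu,y_{\nu'})$ is a coordinate system. Side $\nu$ meets the other segments $\Gamma_{\nu'}$ only at its two vertices.

For small $d>0$, let $\Pi_d$ be the polygon obtained by pushing each side to $\{y_\nu=d\}$. We set
$$\Sigma_d=\Pi_d\cup\bigcup_\nu\{|y_\nu|\leq d\}.$$
The sets $\{|y_\nu|\leq d\}$ are the corridors in which later beams will travel.

\subsection{The starting point}

Let $\lambda_0$ be a large integer. Set $\mu=c_0\lambda_0$, where $c_0\in(0,1)$ is fixed below, and
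$$m^2=\lambda_0^2+\mu^2,\qquad P=\partial^2_{tt}-\Delta+m^2.$$
We call a function on $\TT\times\Omega$ \emph{symmetric} if it is real, even in $t$ and $2\pi/\lambda_0$-periodic in $t$.

Let $\phi_1$ solve $(-\Delta+\mu^2)\phi_1=0$ in $\{r<r_0\}$, with boundary value $1$. The maximum principle gives $0<\phi_1\leq1$, and $\phi_1\leq e^{-c\mu}$ in $\{r\leq r_0/2\}$. Elliptic estimates at scale $1/\mu$ give $\|\phi_1\|_{\Cc^n}\leq C_n\mu^n$. In particular, $\phi_1\geq1/2$ within a distance $3c_1/\mu$ of the boundary, for some $c_1>0$. The open sets
$$\Oc_1=\{r<r_0-2c_1/\mu\},\qquad\Oc_2=\{r>r_0-3c_1/\mu\}$$
cover $\Omega$. Gluing $\phi_1$ to the constant $1$ with a cut-off at scale $1/\mu$, we obtain $\phi\in\Cc^\infty(\Omega)$ such that
$$\phi=\phi_1\text{ in }\Oc_1,\qquad\tfrac12\leq\phi\leq1\text{ in }\Oc_2,\qquad\|\phi\|_{\Cc^n}\leq C_n\mu^n.$$
The constants do not depend on $c_0$ when $\mu$ is large. We fix $c_0$ so that $|\Delta\phi|\leq\lambda_0^2/4$, and we set
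$$u_0=\phi(x)\cos(\lambda_0t).$$
Then $Pu_0=0$ in $\TT\times\Oc_1$.

The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem-G}
There is a linear operator $\Gc$ acting on symmetric functions such that $P\Gc F=F$ in $\TT\times\Uc$ and, for all integers $\sigma\geq1$ and all $\lambda\geq\lambda_0$,
$$\|\Gc F\|_{\sigma+1,\lambda}\leq C_\sigma\|F\|_{\sigma,\lambda}.$$
The constant $C_\sigma$ does not depend on $\lambda_0$ or $\lambda$.
\end{lemma}

\subsection{The iteration}

\begin{defi}\label{def-state}
Let $N\geq10^4$ be an integer and let $\ell=22N$. A \emph{state of level $N$} is a triple $(\lambda,u,g)$, where $\lambda$ is a positive integer multiple of $\lambda_0$, $u$ is smooth and symmetric, and $g\in\Cc^\infty(\Omega,\RR)$. Setting $M_\sigma=\|u\|_{\sigma,\lambda}+\|g\|_{\sigma,\lambda}$, we require that:
\begin{itemize}
\item[a)] $Pu+gu^2=Pu_0$ in $\TT\times\Uc$, and $g=0$ on $\Sigma_{1/\lambda}$;
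\item[b)] $\|u\|_{L^2(\TT\times\Pi_{1/\lambda})}\leq\lambda^{-N}$;
\item[c)] $M_\ell\leq\lambda$;
\item[d)] $\|u-u_0\|_{\Cc^6}+\|g\|_{\Cc^6}\leq\lambda_0^{-50}-\lambda^{-50}$.
\end{itemize}
\end{defi}

\begin{prop}\label{prop-step}
There are constants $\Lambda_N$ and $C_{\sigma,N}$ such that the following holds for every sufficiently large $\lambda_0$. Let $(\lambda,u,g)$ be a state of level $N$ with $\lambda\geq\Lambda_N$. Then there is a state $(\lambda',u',g')$ of level $N$, with $\lambda'=\lambda^{21}$, such that
\begin{align}
\|u'\|_{L^2(\TT\times\Pi_{1/\lambda'})}&\leq(\lambda')^{-N-1},\label{st1}\\
\|u'-u\|_{\ell,\lambda'}+\|g'-g\|_{\ell,\lambda'}&\leq(\lambda')^{-N/100},\label{st2}\\
\|u'\|_{\sigma,\lambda'}+\|g'\|_{\sigma,\lambda'}&\leq C_{\sigma,N}(1+M_\sigma)\quad\text{for all integers }\sigma\geq\ell.\label{st3}
\end{align}
\end{prop}

We postpone its proof to Sections \ref{sec-beam} and \ref{sec-step}.\\

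\begin{demo}[Proof of Theorem \ref{th-neg}]

\step{Step 1: a solution near the polygon} Let $N_0=10^4$. For large $\lambda_0$, the triple $(\lambda_0,u_0,0)$ is a state of level $N_0$, and $\lambda_0\geq\Lambda_{N_0}$.

Suppose that we apply Proposition \ref{prop-step} repeatedly at a level $N$. By \eqref{st3}, $M_{22(N+1)}$ grows at most geometrically, while $\lambda$ grows doubly exponentially. In view of \eqref{st1}, after finitely many steps we reach a state of level $N+1$ with $\lambda\geq\Lambda_{N+1}$. We then continue at level $N+1$, and so on.

The level tends to infinity. By \eqref{st2} and \eqref{moser}, the states converge in $\Cc^\infty$. The limit $(u,g)$ satisfies
$$u=0\text{ in }\TT\times\Pi,\qquad Pu+gu^2=0\text{ in }\TT\times\Oc_1,\qquad\|u-u_0\|_{\Cc^6}+\|g\|_{\Cc^6}\leq\lambda_0^{-50}.$$
It remains to turn $u$ into a solution of an autonomous equation over $\Oc_2$.

\step{Step 2: a correction at the zeros of $u$} Let $h$ be smooth and symmetric. By Whitney's theorem on even functions \cite{Whi}, $h$ is a smooth function of $x$ and of $\tau=\cos(\lambda_0t)\in[-1,1]$. Since $\partial_th$ vanishes wherever $\sin(\lambda_0t)$ does, we have
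\begin{equation}\label{dtau}
|\partial_\tau h|\leq C\lambda_0^{-2}\|\partial^2_{tt}h\|_{L^\infty}.
\end{equation}
For $x\in\Oc_2$, the function $u$ is thus increasing in $\tau$. It has a single zero $t_0(x)$ in $(0,\pi/\lambda_0)$, and $|\partial_tu|^2-|\nabla u|^2\geq\lambda_0^2/8$ at this zero. Set
$$q(x)=-\frac{\partial^2_{tt}u-\Delta u}{2(|\partial_tu|^2-|\nabla u|^2)}\big(t_0(x),x\big).$$
This function vanishes in $\Oc_1\cap\Oc_2$ by the equation, and we extend it by $0$ to $\Oc_1$. It would vanish identically if $u$ were equal to $u_0$. Rescaling the variables by $\lambda_0$, we deduce that $\|qu^2\|_{\Cc^4}\leq C\lambda_0^{-46}$.

Replace $u$ by $u+qu^2$. This changes neither its zeros nor its values over $\Oc_1$. By the choice of $q$, the function
$$\Phi=-(\partial^2_{tt}u-\Delta u+\alpha u)$$
now vanishes wherever $u$ does.

\step{Step 3: the nonlinearity} Over $\Oc_2$, \eqref{dtau} gives
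$$\partial_\tau u=\phi+O(\lambda_0^{-46})>0,\qquad\partial_\tau\Phi=(\lambda_0^2-\alpha)\phi+\Delta\phi+O(\lambda_0^{-46})>0.$$
Hence $\Phi=f_2(x,u)$, where $f_2$ is smooth on the closed region swept by the values of $u$, with $\partial_uf_2>0$ and $f_2(x,0)=0$. Extend $\partial_uf_2$ to a smooth positive function on $\Oc_2\times\RR$ equal to $1$ for $|u|\geq2$, and integrate from $u=0$. This extends $f_2$.

Over $\Oc_1$, we have $\Phi=f_1(x,u)$, where
$$f_1(x,u)=(m^2-\alpha)u+g(x)\theta(u)u^2$$
and $\theta\in\Cc_c^\infty(\RR)$ equals $1$ on $[-2,2]$. This function is also increasing and vanishes at $u=0$.

Let $f$ be the combination of $f_1$ and $f_2$ by a partition of unity in $x$. Then $f(x,u)=\Phi$ everywhere along $u$, $f(x,0)=0$ and $\partial_uf>0$. Moreover, $f$ is affine in $u$ for large $|u|$, so it satisfies (iv). Finally, $u$ is not stationary because it is close to $u_0$.
\end{demo}

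\section{A beam which emits a prescribed source}\label{sec-beam}

In this section and the next one, $N$ is fixed, $\lambda$ is a large multiple of $\lambda_0$, and
$$\ell=22N,\qquad k=\lambda^{21},\qquad\varepsilon=\lambda^{9-N},\qquad a=\lambda^{-N/3}.$$
Note that $m\leq2\lambda$ and $\varepsilon\leq\lambda^{-10}a$. Constants may depend on the geometry, on $N$ and on the number of derivatives, but not on $\lambda$, on $\lambda_0$ or on the state.

A symmetric function $F$ is \emph{slow} if
$$F=\sum_{|j|\leq\lambda^2}F_j(x)e^{ijt}\quad\text{with}\quad\sum_j\|F_j\|_{\Cc^n}\leq C_n\varepsilon\lambda^{3n}\ \text{ for all }n.$$
A function is \emph{negligible} if its $\Cc^n$ norm is at most $C_n\lambda^{-\ell}k^n$ for all $n$. We work in one strip $\Sc$ and drop the index $\nu$.

\begin{prop}\label{prop-beam}
Let $b$ and $F$ be slow, with $F$ supported in $\TT\times Z$ for a compact set $Z\subset\Sc$. Let $\zeta(y)$ be a cut-off function at scale $\lambda^{-3}$, equal to $1$ on $Z$. Then there exist a symmetric function $W$ on $\TT\times\Sc$, supported in $\{y\in\supp\zeta\}$, and a real function $h(x)$, supported in $Z$, such that
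$$\|W\|_{\Cc^n}+\|h\|_{\Cc^n}\leq C_n\lambda^{9-N/3}k^n\quad\text{for all }n,$$
and such that $PW+h(b+W)^2-F$ is negligible and supported in $\{y\in\supp\zeta\}$.
\end{prop}

The rest of the section proves this proposition.

\step{Step 1: profiles} A \emph{profile} is a formal finite sum
$$U=\sum U_{jnpq}(x)\,e^{i(jt+n\eta+p\vartheta_++q\vartheta_-)},$$
where $j,n\in\lambda_0\ZZ$ and $p,q\in\ZZ$ satisfy $|j|,|n|\leq C\lambda^3$ and $|p|,|q|\leq C$. We require that $U$ be real and invariant under $(t,\vartheta_+,\vartheta_-)\mapsto(-t,\vartheta_-,\vartheta_+)$. A profile is \emph{evaluated} by substituting
$$\eta=\lambda^4y,\qquad\vartheta_\pm=k(\pm t-s).$$
The result is a symmetric function. We write $U=O(\delta)$ if, for every $\sigma$,
\begin{equation}\label{wiener}
\sum_{j,n,p,q}e^{|j|/\lambda^2}\|U_{jnpq}\|_{\Cc^\sigma}\leq C_\sigma\,\delta\,\lambda^{3\sigma}.
\end{equation}
The product of $O(\delta)$ and $O(\delta')$ is $O(\delta\delta')$. Slow functions are $O(\varepsilon)$. The evaluation of a profile $O(\delta)$ has $\Cc^\sigma$ norm at most $C_\sigma\delta k^\sigma$.

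The \emph{resonant part} of a profile is the sum of its terms with $n=p=q=0$. A profile is \emph{admissible} if all its coefficients are supported in $\{y\in\supp\zeta\}$, and if those with $p=q=0$ or $pq\neq0$ are supported in $Z$.

Let $\Pc$ be the operator on profiles given by the chain rule, so that applying $\Pc$ and evaluating is the same as evaluating and applying $P$. It acts on each coefficient separately.

\begin{lemma}\label{lem-nonres}
Let $G=O(\delta)$ be admissible with no resonant part, and let $n_0$ be a fixed integer. There is an admissible profile $V=O(\delta)$ such that $\Pc V-G$ is admissible and $O(\lambda^{-n_0}\delta)$. If $G$ has no term with $p=q=0$, then $V=O(\delta/k)$.
\end{lemma}

\begin{demo}
We have $\Delta=\partial^2_{ss}+(\partial_sJ/J)\partial_s+(J^{-1}\partial_y)^2$. On the coefficient of index $(j,n,p,q)$, write $\Pc=\mathcal L+\mathcal L'$ as in the following table. The last column is the factor by which $\mathcal L'$ can increase the bounds \eqref{wiener}.
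$$\begin{array}{l|l|l}
\text{case}&\mathcal L&\mathcal L'\\\hline
pq\neq0&4pqk^2&k\lambda^3\\
p\neq0,\ q=0&2ipk\big(\partial_s+ij+\partial_sJ/(2J)\big)&\lambda^{14}\\
p=0,\ q\neq0&2iqk\big(\partial_s-ij+\partial_sJ/(2J)\big)&\lambda^{14}\\
p=q=0,\ n\neq0&n^2\lambda^8J^{-2}&|n|\lambda^7
\end{array}$$
In the first and last cases, we invert $\mathcal L$ by division, which preserves supports. In the other two, we solve $(\partial_s\pm ij+\partial_sJ/(2J))c=c_*$ by
$$c(s,y)=J^{-1/2}\int_0^se^{\mp ij(s-s')}\big(J^{1/2}c_*\big)(s',y)\,{\rm d}s'.$$
This preserves the support in $y$. It also preserves the bounds \eqref{wiener}, since $|j|\leq C\lambda^3$.

In all cases, $\mathcal L'\mathcal L^{-1}$ gains a factor $\lambda^{-1}$. So we take $V=\mathcal L^{-1}\sum_{i<n_0}(-\mathcal L'\mathcal L^{-1})^iG$. These operations respect the reality and the symmetry of profiles.
\end{demo}

\step{Step 2: the beam} Set
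$$\beta(\theta)=\sum_{j\in\lambda_0\ZZ,\ |j|\leq\lambda^3}e^{-|j|/\lambda^2}e^{ij\theta},\qquad\beta(\theta)^2=\sum_jB_je^{ij\theta}.$$
All the coefficients of $\beta$ are positive and its constant coefficient is $1$. Hence
\begin{equation}\label{Bj}
B_j=B_{-j}\geq e^{-|j|/\lambda^2}\quad\text{for }j\in\lambda_0\ZZ,\ |j|\leq\lambda^3.
\end{equation}
Define
$$w=a\,\zeta(y)J^{-1/2}\big(\beta(t-s+\eta)\cos\vartheta_++\beta(-t-s+\eta)\cos\vartheta_-\big).$$
This profile is admissible and $O(a\lambda^3)$. It satisfies $\mathcal Lw=0$, so $\Pc w=O(a\lambda^{17})$. Lemma \ref{lem-nonres} provides an admissible profile $w_0$ with
$$w_0-w=O(a\lambda^{-4}),\qquad\Pc w_0=O(\lambda^{-\ell}).$$
Over $Z$, the terms of $w^2$ with $p=q=0$ add up to
\begin{equation}\label{mean}
\frac{a^2}{2J}\sum_jB_j\,e^{ij(\eta-s)}\big(e^{ijt}+e^{-ijt}\big).
\end{equation}
Each time frequency is thus attached to its own frequency in $\eta$. This is what allows a time-independent coefficient to select it.

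\step{Step 3: the linear problem} Let $\Rc=O(\delta)$ be admissible, with resonant part $\sum_j\Rc_j(x)e^{ijt}$. The coefficients $\Rc_j=\Rc_{-j}$ are real and supported in $Z$. Set
$$\mathcal T=\sum_{|j|>\lambda^3}\Rc_je^{ijt},\qquad\dot h=\frac J{a^2}\sum_{|j|\leq\lambda^3}\frac{\Rc_j}{B_j}\,e^{ij(s-\eta)}.$$
If $\delta\leq1$, the tail $\mathcal T$ is negligible, because the weight in \eqref{wiener} exceeds $e^\lambda$ on its terms.

The profile $\dot h$ is independent of $t$ and $\vartheta_\pm$, and it is supported in $Z$. By \eqref{Bj} and the weight in \eqref{wiener}, we have $\dot h=O(a^{-2}\delta)$. By \eqref{mean}, the resonant part of $\dot hw^2$ is exactly $\sum_{|j|\leq\lambda^3}\Rc_je^{ijt}$.

Therefore $\Rc-\mathcal T-\dot hw^2$ is admissible, is $O(\lambda^6\delta)$, and has no resonant part. Lemma \ref{lem-nonres} gives an admissible $\dot V=O(\lambda^6\delta)$ such that
\begin{equation}\label{lin}
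\Pc\dot V+\dot hw^2=\Rc-\mathcal T+O(\lambda^{-1}\delta),
\end{equation}
where the remainder is admissible.

\step{Step 4: the nonlinear problem} Suppose that we have an admissible $V=O(\lambda^6\varepsilon)$, and a profile $h=O(a^{-2}\varepsilon)$ which is supported in $Z$ and independent of $t$ and $\vartheta_\pm$. Set $U=b+w_0+V$, and suppose that
$$F-\Pc V-hU^2=\Rc+\text{negligible tails},$$
where $\Rc=O(\delta)$ is admissible and $\delta\leq\varepsilon$. This holds initially with $V=h=0$ and $\delta=\varepsilon$.

Replace $(V,h)$ by $(V+\dot V,h+\dot h)$. By \eqref{lin}, apart from the new tail $\mathcal T$, the new residual is
$$O(\lambda^{-1}\delta)-\dot h\,(U^2-w^2)-(h+\dot h)(2U+\dot V)\dot V.$$
It is admissible, since the last two terms are supported in $Z$. We have $U=O(a\lambda^3)$ and $U-w=O(a\lambda^{-4})$. So these two terms are respectively $O(\lambda^{-1}\delta)$ and $O(\lambda^9\varepsilon a^{-1}\delta)$, and the latter is also $O(\lambda^{-1}\delta)$.

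After $\ell$ such rounds, the residual is negligible. The constants, including those which bound the degrees of the profiles, have changed only finitely many times. The evaluations of $W=w_0+V=O(a\lambda^3)$ and of $h=O(\lambda^{9-N/3})$ satisfy Proposition \ref{prop-beam}. \hfill$\square$

\section{Proof of Proposition \ref{prop-step}}\label{sec-step}

Let $(\lambda,u,g)$ be a state of level $N$. We have $\lambda'=k$.

\step{Step 1: the source needed to cancel the leak} Choose two cut-off functions $\chi$ and $\tilde\chi$ at scale $1/\lambda$. The first equals $1$ on $\Pi_{1/(3\lambda)}$ and is supported in $\Pi_{2/(3\lambda)}$. The second equals $1$ on $\Pi_{4/(5\lambda)}$ and is supported in $\Pi_{1/\lambda}$.

Let $e=\tilde\chi u$, and let $e_\flat$ be its spectral projection on $\{-\partial^2_{tt}-\Delta\leq\lambda^4\}$. The spectral theorem gives, for every integer $\sigma$,
\begin{equation}\label{high}
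\|e-e_\flat\|_{\sigma,\lambda'}\leq C_\sigma\lambda^{-\sigma}M_\sigma.
\end{equation}
By b) and the Sobolev embedding, the $\Cc^n$ norms of the time Fourier coefficients of $e_\flat$ have sum at most $C_n\lambda^{6+2n-N}$. Hence the function
$$R=[P,\chi]e_\flat=\sum_{|j|\leq\lambda^2}R_je^{ijt}\quad\text{satisfies}\quad\sum_j\|R_j\|_{\Cc^n}\leq C_n\varepsilon\lambda^{2n}.$$

Using a partition of unity at scale $1/\lambda$, we split $R$ into a bounded number of parts with the same bounds. Each part is assigned to a side $\nu$ and is supported in
$$\{1/4\leq\lambda y_\nu\leq3/4\}\cap\Pi_{3/(4\lambda)}.$$
We can arrange that each part is of one of two types. Either it stays at a fixed distance from all the other segments $\Gamma_{\nu'}$. Or it is supported in a fixed small neighborhood of the vertex shared with one side $\nu'$, and stays at a fixed distance from the remaining segments.

\step{Step 2: opening the gaps} Fix smooth $1$-periodic functions $G$, $H$ and $\tilde G$. The first two have mean value $1$ and are supported in $(0.4,0.6)+\ZZ$ and $(0.1,0.2)+\ZZ$ respectively. The third equals $1$ on $\supp G$ and is supported in $(0.3,0.7)+\ZZ$.

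We multiply each part of the first type by $G(\lambda^3y_\nu)$, and each part of the second type by $G(\lambda^3y_\nu)H(\lambda^3y_{\nu'})$. Let $F_\nu$ be the sum of the resulting functions assigned to $\nu$. It is slow. We claim that there is a slow function $v_0$, supported in the union of the supports of the parts, such that
\begin{equation}\label{homog}
Pv_0-R+\sum_\nu F_\nu\ \text{ is negligible.}
\end{equation}

Indeed, consider one part $R_*$. Its multiplier is $\Theta(\lambda^3Y)$, where $Y=(Y_1,Y_2)$ is a coordinate system and $\Theta$ is periodic with mean value $1$. On functions $V(t,x,\xi)$ which are periodic in $\xi\in\RR^2$ and evaluated at $\xi=\lambda^3Y(x)$, the operator $P$ acts as
$$-\lambda^6\sum_{p,q}\langle\nabla Y_p,\nabla Y_q\rangle\,\partial_{\xi_p}\partial_{\xi_q}+\mathcal L'.$$
On functions satisfying the bounds of $R$, together with all their $\xi$-derivatives, $\mathcal L'$ loses at most a factor $C\lambda^5$. Both operators preserve the support in $x$ and the property of having zero mean in $\xi$. The first is elliptic in $\xi$, and so it is invertible on functions of zero mean. A Neumann series with $\ell$ terms, applied to $R_*(1-\Theta(\xi))$, proves the claim.

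Let $Z_\nu$ be the spatial support of $F_\nu$. Choose $\zeta_0\in\Cc_c^\infty((1/5,4/5))$ equal to $1$ on $[1/4,3/4]$, and set
$$\zeta_\nu=\zeta_0(\lambda y_\nu)\,\tilde G(\lambda^3y_\nu).$$
The choices of $G$ and $H$ ensure that, for large $\lambda$,
\begin{equation}\label{gaps}
\zeta_\nu=1\text{ on }Z_\nu,\qquad Z_\nu\cap\supp\zeta_{\nu'}=\emptyset\ \text{ for }\nu'\neq\nu,\qquad Z_\nu\cap\Sigma_{1/\lambda'}=\emptyset.
\end{equation}
Moreover, $\supp\zeta_\nu$ is contained in $\Sigma_{1/\lambda}$ and does not meet $\Pi_{1/\lambda'}$.

\step{Step 3: adding the beams} The function $b=(1-\chi)e_\flat+v_0$ is slow. Apply Proposition \ref{prop-beam} in each strip, with the data $b$, $F_\nu$ and $\zeta_\nu$. We obtain $W_\nu$ and $h_\nu$. We multiply $W_\nu$ and the negligible remainder by a fixed cut-off function of $s$, equal to $1$ for $|s|\leq L/2$, and extend them by zero. This changes nothing in $\Uc$. Set
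$$u^\sharp=(1-\chi)u+v_0+\sum_\nu W_\nu,\qquad g'=g+\sum_\nu h_\nu.$$
Then $u^\sharp=0$ on $\Pi_{1/\lambda'}$, and $g'=0$ on $\Sigma_{1/\lambda'}$.

The difference $u^\sharp-u$ is supported in $\Sigma_{1/\lambda}$, where $g=0$. So the new beams do not interact with the old coefficient $g$. On $Z_\nu$, \eqref{gaps} gives
$$u^\sharp=b+W_\nu+e_\sharp,\qquad\text{where }e_\sharp=(1-\chi)(e-e_\flat).$$
Using a), the identity $\chi Pu_0=0$, and \eqref{homog}, we find that
$$Pu^\sharp+g'(u^\sharp)^2=Pu_0+\Ec\quad\text{in }\TT\times\Uc,$$
where
$$\Ec=-[P,\chi](e-e_\flat)+\sum_\nu h_\nu\,e_\sharp\,(2b+2W_\nu+e_\sharp)+\Ec_0$$
and $\Ec_0$ is symmetric and negligible.

By \eqref{high}, c) and \eqref{moser}, we have $|e_\sharp|\leq1$. We also have $\chi u=\chi e_\flat+\chi(e-e_\flat)$. Hence, for all $\sigma\geq\ell$,
\begin{align}
\|\Ec\|_{\sigma-1,\lambda'}&\leq C_\sigma\big(\lambda^{22-\sigma}M_\sigma+\lambda^{-\ell}\big),\label{estE}\\
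\|u^\sharp-u\|_{\sigma,\lambda'}+\|g'-g\|_{\sigma,\lambda'}&\leq C_\sigma\big(\lambda^{9-N/3}+\lambda^{-\sigma}M_\sigma\big).\label{estU}
\end{align}

\step{Step 4: the exact solution} We look for $u'=u^\sharp+v$, where $v$ is symmetric and
\begin{equation}\label{fix}
v=-\Gc\big(\Ec+g'(2u^\sharp v+v^2)\big).
\end{equation}
By Lemma \ref{lem-G}, this gives $Pu'+g'(u')^2=Pu_0$ in $\TT\times\Uc$.

By d) and \eqref{estU}, if $\Lambda_N$ is large, then $\|g'u^\sharp\|_{\Cc^2}\leq C\lambda_0^{-48}$ with a constant independent of $N$. So the linear term of \eqref{fix} has norm at most $1/4$ for $\|\cdot\|_{2,\lambda'}$, provided that $\lambda_0$ is large. Furthermore,
$$\|g'v_1v_2\|_{2,\lambda'}\leq C(\lambda')^2\|v_1\|_{2,\lambda'}\|v_2\|_{2,\lambda'},\qquad\|\Ec\|_{2,\lambda'}\leq C\lambda^{23-\ell}.$$
The contraction principle gives a solution of \eqref{fix} with
$$\|v\|_{2,\lambda'}\leq C\lambda^{23-\ell},\qquad\|v\|_{L^\infty}\leq C\lambda^{65-\ell}.$$

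This solution is smooth, because $\Gc$ gains one derivative. The functions $g'$, $u^\sharp$ and $v$ are bounded by $2$. So \eqref{moser} and \eqref{estU} give, for $\sigma\geq\ell$,
$$\|v\|_{\sigma,\lambda'}\leq C_\sigma\big(\|\Ec\|_{\sigma-1,\lambda'}+\|v\|_{\sigma-1,\lambda'}+\|v\|_{L^\infty}(1+M_\sigma)\big).$$
We absorb the middle term by interpolation with $L^2$. With \eqref{estE}, we get
\begin{equation}\label{estV}
\|v\|_{\sigma,\lambda'}\leq C_\sigma\lambda^{65-\ell}(1+M_\sigma).
\end{equation}

We can now conclude, for $\lambda$ large.
\begin{itemize}
\item On $\Pi_{1/\lambda'}$ we have $u'=v$. Since $23-22N<-21(N+1)$, we obtain \eqref{st1}, hence b).
\item Since $9-N/3<-21N/100$, estimates \eqref{estU} and \eqref{estV} with $\sigma=\ell$ give \eqref{st2}.
\item The same estimates for general $\sigma$ give \eqref{st3}. This implies c), because $C(1+\lambda)\leq\lambda'$.
\item By \eqref{st2} and \eqref{moser}, the increments have $\Cc^6$ norm at most $C(\lambda')^{-92}\leq\lambda^{-50}-(\lambda')^{-50}$. This gives d). \hfill$\square$
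\end{itemize}

\section{Application 1: the flat torus and the round sphere}\label{sec-app1}

If the Gauss curvature is non-negative, the Gauss--Bonnet formula shows that each component of a convex enclosure is a disk. On a flat torus, a compact set containing a non-contractible loop is therefore not enclosed.

\begin{coro}
On a flat torus, let $\gamma$ be continuous and positive along a non-contractible loop. Then, for every $f$ satisfying {\normalfont(iv)}, all the solutions of \eqref{eq} tend weakly to $0$.
\end{coro}

By contrast, consider in $\RR^2/\ZZ^2$ the disks of radii $2/5$ and $1/4$ centered at $(0,0)$ and $(1/2,1/2)$. They are disjoint, and every geodesic meets the interior of one of them. By Theorem \ref{th-neg}, a damping supported in these disks fails for some smooth nonlinearity.

On the round sphere, a strictly convex disk lies in an open hemisphere. So a \emph{connected} compact set is not enclosed if and only if it meets every great circle. In this special case, our criterion agrees with the geometric control condition. In particular, a continuous damping which is positive on a closed half of a great circle stabilizes all nonlinearities strongly.

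\section{Application 2: the geometric control condition}\label{sec-app2}

\begin{coro}
On every closed surface, there is a smooth damping with the following properties. It satisfies the geometric control condition, it vanishes only on a set of arbitrarily small area, and \eqref{eq} has a non-stationary periodic solution for some smooth increasing nonlinearity satisfying {\normalfont(iv)}.
\end{coro}

\begin{demo}
Take a geodesic triangulation by small triangles. After moving the vertices slightly, no two edges leave a vertex in opposite directions. Then the union of the edges contains no complete geodesic. By compactness, the same is true of its closed $\delta$-neighborhood when $\delta$ is small.

Inside each triangle, choose a strictly convex disk whose interior contains all the points at distance at least $\delta$ from the edges. The union $D$ of these disks is a convex enclosure. Take $\gamma$ positive exactly in the interior of $D$, and apply Theorem \ref{th-neg}.
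\end{demo}

\section{Application 3: hyperbolic surfaces}\label{sec-app3}

Let $\Omega$ have curvature $-1$. By a theorem of Jin \cite{Jin}, Assumption (v) holds for every smooth non-zero damping, see \cite[Section 12]{JL}.

\begin{coro}
Let $\gamma\geq0$ be smooth on a closed hyperbolic surface.
\begin{itemize}
\item[a)] Suppose that $\gamma$ is positive on a connected compact set $K$ whose complementary components are disks or annuli. Then, for every $f$ satisfying {\normalfont(iv)}, all the solutions of \eqref{eq} tend to $0$ strongly in $H^1\times L^2$.
\item[b)] Suppose that $\gamma$ is supported in a finite union of disjoint embedded closed geodesic disks. Then \eqref{eq} has a non-stationary periodic solution for some smooth $f$ satisfying {\normalfont(iv)}.
\end{itemize}
\end{coro}

\begin{demo}
Part b) is a case of Theorem \ref{th-neg}. For a), suppose that $K$ lies in the interior of a convex enclosure $D$, which we may assume connected. Let $D'$ be the closure of a component of $\Omega\setminus D$. By Gauss--Bonnet, its Euler characteristic is negative.

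The set $D'$ lies in a component $Y$ of $\Omega\setminus K$, which is a disk or an annulus. So $D'$ is planar and has at least three boundary curves. One of them bounds a disk in $Y$ on the side opposite to $D'$. Since $D$ is connected, it lies in this disk. This is absurd because $K\subset D$. Hence $K$ is not enclosed, and Theorem \ref{th-pos} applies.
\end{demo}

\appendix
\section{Estimates of the resolvent in the collar}\label{app}

We prove Lemma \ref{lem-G}. Choose a smooth $\tilde\gamma\geq0$ which vanishes on $\overline\Uc$ and is positive outside $\{|r|\leq2r_0\}$. The function $e^r$ is strictly convex on $\{|r|\leq2r_0\}$, so every geodesic leaves this set within a fixed time. Thus $\tilde\gamma$ satisfies the geometric control condition.

For $\xi\in\RR$, set $\mu_\xi=(1+|\xi|)^{1/2}$ and $Q_\xi=-\Delta-\xi+i\mu_\xi\tilde\gamma$. We claim that
\begin{equation}\label{res}
\|Q_\xi^{-1}\|_{\mathcal L(L^2)}\leq C/\mu_\xi.
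\end{equation}
For large positive $\xi$, this is the resolvent form of the exponential decay of the linear equation with damping $\tilde\gamma$, proved by Rauch and Taylor \cite{RT}; see \cite[Theorem A.1 and Proposition B.2]{JL} for the equivalence. For $\xi\leq-1$, it follows by taking the real part of $\langle Q_\xi v,v\rangle$. For bounded $\xi$, an element of the kernel is an eigenfunction of $\Delta$ which vanishes where $\tilde\gamma>0$, so it is zero. The Fredholm alternative and continuity in $\xi$ complete the proof of \eqref{res}.

For $F=\sum_jF_j(x)\cos(jt)$, we set
$$\Gc F=\sum_j\operatorname{Re}\big(Q_{j^2-m^2}^{-1}F_j\big)\cos(jt).$$
Since $\tilde\gamma=0$ in $\Uc$, we have $P\Gc F=F$ there.

Let $\xi=j^2-m^2$, $v=Q_\xi^{-1}F_j$ and $\Lambda=\lambda+|j|$. Since $m\leq2\lambda$, we have $\mu_\xi\leq C\Lambda$ and $\Lambda\leq C\lambda\mu_\xi$. Elliptic regularity gives
$$\|v\|_{H^{\sigma+1}}\leq C\big(\|F_j\|_{H^{\sigma-1}}+\Lambda^2\|v\|_{H^{\sigma-1}}\big).$$
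By interpolation and \eqref{res}, it follows that
\begin{align*}
\|v\|_{H^{\sigma+1}}+\Lambda^{\sigma+1}\|v\|_{L^2}&\leq C\big(\|F_j\|_{H^{\sigma-1}}+\Lambda^{\sigma+1}\|v\|_{L^2}\big)\\
&\leq C\lambda\big(\|F_j\|_{H^\sigma}+\Lambda^\sigma\|F_j\|_{L^2}\big).
\end{align*}
Dividing by $\lambda^{\sigma+1}$ and summing the squares over $j$ proves the lemma. \hfill$\square$

\begin{thebibliography}{99}

\bibitem{AB} S. Alinhac and M. S. Baouendi, \emph{A non uniqueness result for operators of principal type}, Math. Z. 220 (1995), 561--568.

\bibitem{ABDP} J. A. Armstrong, N. Bloembergen, J. Ducuing and P. S. Pershan, \emph{Interactions between light waves in a nonlinear dielectric}, Phys. Rev. 127 (1962), 1918--1939.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992), 1024--1065.

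\bibitem{BGL} S. Betelu, R. Gulliver and W. Littman, \emph{Boundary control of PDEs via curvature flows: the view from the boundary, II}, Appl. Math. Optim. 46 (2002), 167--178.

\bibitem{Daf} C. M. Dafermos, \emph{Asymptotic behavior of solutions of evolution equations}, in Nonlinear Evolution Equations, Academic Press, 1978, 103--123.

\bibitem{DLZ} B. Dehman, G. Lebeau and E. Zuazua, \emph{Stabilization and control for the subcritical semilinear wave equation}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 525--551.

\bibitem{FLL} S. Filippas, C. Laurent and M. L\'eautaud, \emph{Invisible solutions for Schr\"odinger and wave equations II. Geometric control}, arXiv:2612.30996.

\bibitem{Jin} L. Jin, \emph{Damped wave equations on compact hyperbolic surfaces}, Comm. Math. Phys. 373 (2020), 771--794.

\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, \emph{Diffractive nonlinear geometric optics with rectification}, Indiana Univ. Math. J. 47 (1998), 1167--1241.

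\bibitem{JL13} R. Joly and C. Laurent, \emph{Stabilization for the semilinear wave equation with geometric control condition}, Anal. PDE 6 (2013), 1089--1119.

\bibitem{JL} R. Joly and C. Laurent, \emph{Decay of semilinear damped wave equations: cases without geometric control condition}, Ann. H. Lebesgue 3 (2020), 1241--1289. Statement numbers refer to arXiv:1901.06169.

\bibitem{LL} C. Laurent and C. Loyola, \emph{Global propagation of analyticity and unique continuation for semilinear waves}, arXiv:2407.02866.

\bibitem{LR} N. Lerner and L. Robbiano, \emph{Unicit\'e de Cauchy pour des op\'erateurs de type principal}, J. Analyse Math. 44 (1984/85), 32--66.

\bibitem{LLZ} Z. Liao, Q. L\"u and X. Zhang, \emph{Observability of wave equations with time- and space-dependent potentials: a counterexample under GCC and a positive criterion on the disk}, arXiv:2610.25327.

\bibitem{Met} G. M\'etivier, \emph{Counterexamples to Holmgren's uniqueness for analytic non linear Cauchy problems}, Invent. Math. 112 (1993), 217--222.

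\bibitem{RT} J. Rauch and M. Taylor, \emph{Exponential decay of solutions to hyperbolic equations in bounded domains}, Indiana Univ. Math. J. 24 (1974), 79--86.

\bibitem{Whi} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. 10 (1943), 159--160.

\bibitem{Zua} E. Zuazua, \emph{Exponential decay for the semilinear wave equation with locally distributed damping}, Comm. Partial Differential Equations 15 (1990), 205--235.

\end{thebibliography}

\end{document}
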